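# A reverse Minkowski theorem for sublattices of arbitrary rank

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $L$ be a lattice of rank $n$ in a Euclidean space. The determinant $\det M$ of a sublattice $M$ of $L$ is its covolume in its real span $M_{\mathbf R}$, with the convention $\det\{0\}=1$. The sublattice $M$ is primitive if $M=L\cap M_{\mathbf R}$. Minkowski's first theorem shows that a lattice of small determinant has many short vectors. The converse statements concern the following class of lattices.

**Definition 1.** *A lattice is sparse if all its sublattices have determinant at least $1$. It is stable if it is sparse and has determinant $1$.*

Regev and Stephens-Davidowitz [9] proved the following conjecture of Dadush.

**Theorem RS.** *Put $t_n=10(\log n+2)$. Every sparse lattice $L$ of rank $n$ satisfies*
$$\sum_{x\in L}e^{-\pi t_n^2|x|^2}\le \frac32 .$$

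Counting vectors amounts to counting sublattices of rank one. We address the same problem in arbitrary rank.

**Definition 2.** *For $0\le k\le n$ and $H>0$, let $N_k(L,H)$ be the number of primitive sublattices of $L$ of rank $k$ and determinant at most $H$.*

Thus $N_k(\mathbf Z^n,H)$ counts the $k$-dimensional subspaces of $\mathbf Q^n$ of height at most $H$. For $0<k<n$, Schmidt [11, 12] proved that it is asymptotic to $c(n,k)H^n$ as $H$ tends to infinity, with $c(n,k)>0$. Thunder [14] and Kim [6] obtained such formulas for other lattices. These results concern a fixed dimension. Hastings [5] observed that Schmidt's formula would need additional estimates before it could be used in high dimension, and found a way around it. Theorem RS does not fill this gap. The Plücker embedding leads to a lattice of rank $\binom nk$, and even when that lattice is sparse the resulting bound is $\exp\big(O(H^2\log^2\binom nk)\big)$.

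Our main result is uniform in all the parameters.

**Theorem 1.** *There is an absolute constant $c_1$ such that*
$$N_k(L,H)\le c_1\binom nk H^n \tag{1.1}$$
*for every sparse lattice $L$ of rank $n$, every $k$ with $0\le k\le n$ and every $H\ge 1$.*

The binomial coefficient cannot be lowered, since $N_k(\mathbf Z^n,1)=\binom nk$. The exponent cannot be lowered either, by Schmidt's formula. To our knowledge, (1.1) is new even for $L=\mathbf Z^n$.

In Section 2 we state two results on Koecher's zeta function. Theorem 2 is the upper bound from which Theorem 1 is derived. Theorem 3 shows that $\mathbf Z^n$ is exactly extremal, which was previously known for $k=1$ and, by duality, for $k=n-1$. Section 3 contains preliminaries. Among them is Bost's tensor product conjecture, proved in a recent preprint of Chen and Yuan [1], on which our three theorems depend. In Section 4 we compare the zeta functions of a lattice with those of a sublattice and of the corresponding quotient. Theorems 2, 3 and 1 are then proved in Sections 5, 6 and 7.

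## 2. Koecher zeta functions

**Definition 3.** *Let $L$ be a lattice of rank $n$, let $0\le k\le n$, and let $s>n$ be real. We put*
$$Z_k(L,s)=\sum_{M\ \mathrm{primitive}}(\det M)^{-s},\qquad \zeta_k(L,s)=\sum_M(\det M)^{-s},$$
*where $M$ runs over sublattices of $L$ of rank $k$.*

Both series converge for $s>n$, see [7, 12]. The classical count of the subgroups of finite index in $\mathbf Z^k$ gives
$$\zeta_k(L,s)=Z_k(L,s)\prod_{l=0}^{k-1}\zeta(s-l), \tag{2.1}$$
where $\zeta$ is Riemann's function. Hence the two series are maximized by the same lattices.

**Theorem 2 (Uniform bound).** *There are absolute constants $c_2,c_3>0$ such that*
$$Z_k(L,n+\tau)\le\zeta_k(L,n+\tau)\le\binom nk+c_2e^{-c_3\tau}\left(\binom nk+\frac1\tau\right) \tag{2.2}$$
*for every sparse lattice $L$ of rank $n$, every $k$ with $0\le k\le n$ and every $\tau>0$.*

**Theorem 3 (Extremality of the cubic lattice).** *For every $\varepsilon>0$ there is a number $s_0$, depending only on $\varepsilon$, with the following property. If $0<k<n$ and $s\ge\max(s_0,n+\varepsilon)$, then every sparse lattice $L$ of rank $n$ satisfies*
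$$Z_k(L,s)\le Z_k(\mathbf Z^n,s), \tag{2.3}$$
*with equality if and only if $L$ is isometric to $\mathbf Z^n$.*

In particular, (2.3) holds in every dimension once $s-n$ exceeds an absolute constant, and it holds for all $s\ge n+\varepsilon$ once $n$ is large. For $k=1$, Eisenberg, Regev and Stephens-Davidowitz [4] proved (2.3) for all $s>n$. We expect this full range to be valid for every $k$, but we do not prove it.

The general scheme of our proofs is that of [4, 9], and goes back to Shapira and Weiss [13]. One maximizes over the compact set of stable lattices. A Laplacian computation, as in [10], places the maximum on the boundary, where Poisson summation splits the lattice. In [4] the argument is completed by a positivity property of Bessel functions. In higher rank, the sublattices of an orthogonal sum are parametrized by matrices, and we proceed differently. Our main tool, Lemma 3, estimates the resulting sum over a tensor product of lattices with an exponentially small loss.

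Our bounds extend to arbitrary lattices. Denote by $d(L)$ the least determinant of a sublattice of $L$, of any rank. It exists because only finitely many sublattices have determinant below a given bound. We have $d(L)\le1$, with equality exactly when $L$ is sparse.

**Corollary 1.** *Every lattice $L$ of rank $n$ satisfies*
$$N_k\big(L,H\,d(L)\big)\le c_1\binom nk H^n\qquad(0\le k\le n,\ H\ge1),$$
*and, for $s\ge n+1$,*
$$d(L)^{-s}\le\sum_{k=0}^nZ_k(L,s)\le(1+2c_2)\,2^n\,d(L)^{-s}.$$

The deduction is given after Lemma 1.

## 3. Sparse lattices and Gaussian sums

Let $A$ be a primitive sublattice of $L$. We identify $L/A$ with the image of $L$ under the orthogonal projection $\mathrm{pr}$ with kernel $A_{\mathbf R}$. Its dual is the lattice $A^\perp$ of vectors of $L^*$ orthogonal to $A$. The map $A\mapsto A^\perp$ is a bijection between the primitive sublattices of $L$ and those of $L^*$, and $\det A^\perp=\det A/\det L$. We therefore have
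$$d(L^*)=\frac{d(L)}{\det L},\qquad d(L/A)\ge\frac{d(L)}{\det A}, \tag{3.1}$$
the inequality being obtained by taking preimages in $L$. If $L$ is stable, then $L^*$ is stable and
$$N_k(L,H)=N_{n-k}(L^*,H),\qquad Z_k(L,s)=Z_{n-k}(L^*,s). \tag{3.2}$$

Orthogonal projections do not increase volumes, so $\det M\ge\det(M\cap A)\det(\mathrm{pr}\,M)$ for every sublattice $M$ of $L$. Thus $L$ is sparse whenever $A$ and $L/A$ are sparse. By Mahler's criterion, the stable lattices of rank $n$ in $\mathbf R^n$ form a compact set.

We call a linear automorphism $g$ a *contraction* if $|gx|\le|x|$ for all $x$, and an *expansion* if $|gx|\ge|x|$ for all $x$. An expansion satisfies
$$\det M\le\det(gM)\le|\det g|\,\det M \tag{3.3}$$
for lattices $M$ of any rank. The first part of the next lemma appears in [4], where it is attributed to Dadush.

**Lemma 1.** *(i) If $L$ is sparse, there is a contraction $g$ of $L_{\mathbf R}$ such that $gL$ is stable.*

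*(ii) For every lattice $L$ and every $K\ge1$, there is an expansion $g$ of $L_{\mathbf R}$ such that*
$$d(gL)\ge\frac1K\quad\text{and}\quad|\det g|=\max\Big(1,\frac1{K\,d(L)}\Big).$$

**Proof.** (i) The contractions $g$ for which $gL$ is sparse form a non-empty compact set. Choose one with $|\det g|$ minimal. Let $A$ be a sublattice of $gL$ of determinant $1$ and of maximal rank; it is primitive. Suppose that $A\ne gL$. Then the non-zero sublattices of $gL/A$ have determinants greater than $1$, and hence bounded away from $1$. We may multiply the orthogonal complement of $A_{\mathbf R}$ by a factor slightly less than $1$ and keep the quotient sparse. The whole lattice then remains sparse, contrary to the choice of $g$.

(ii) Choose $A$ with $\det A=d(L)$. It is primitive, and $L/A$ and $A^*$ are sparse by (3.1). Let $h$ be a contraction such that $hA^*$ is stable. Let $g_0$ act as ${}^th^{-1}$ on $A_{\mathbf R}$ and as the identity on the orthogonal complement. Then $g_0A$ is stable and $g_0L/g_0A=L/A$, so $g_0L$ is sparse. Moreover, $g_0$ is an expansion with $|\det g_0|=1/d(L)$. After composing with an isometry, we may assume that $g_0$ is symmetric and positive.

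If $d(L)\ge1/K$, take for $g$ the identity. Otherwise take $g=g_0^{\,\lambda}$, where $0<\lambda\le 1$ is defined by $\det g_0^{1-\lambda}=K$, and apply (3.3) to $g_0^{1-\lambda}$. ∎

For $K=1$, the lattice $gL$ in (ii) is sparse and $\det(gM)\le\det M/d(L)$ for all $M$. Applying Theorems 1 and 2 to $gL$ gives the upper bounds of Corollary 1. The lower bound is a single term of the sum.

For a lattice $E$, put $\theta(E)=\sum_{x\in E}e^{-|x|^2/2}$.

**Lemma 2.** *(i) For $y\in E_{\mathbf R}$ we have $\sum_{x\in E}e^{-|x+y|^2/2}\le\theta(E)$, with equality only if $y\in E$.*

*(ii) For every expansion $g$ of $E_{\mathbf R}$ we have $\theta(gE)\le\theta(E)\le|\det g|\,\theta(gE)$.*

**Proof.** If $E$ has rank $m$, Poisson's formula reads
$$\sum_{x\in E}e^{-|x+y|^2/2}=\frac{(2\pi)^{m/2}}{\det E}\sum_{w\in E^*}e^{-2\pi^2|w|^2}\cos(2\pi\, w\cdot y).$$
This gives (i). It also gives the second inequality of (ii), because $(gE)^*$ is the image of $E^*$ under the contraction ${}^tg^{-1}$. The first inequality of (ii) holds term by term. ∎

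The tensor product of two lattices carries the scalar product defined by $(x\otimes y)\cdot(x'\otimes y')=(x\cdot x')(y\cdot y')$. Chen and Yuan [1] proved Bost's conjecture that tensor products of semistable Hermitian vector bundles over a number field are semistable. Our stable lattices are the semistable bundles of degree zero over $\mathbf Q$, so we have the following special case.

**Theorem CY.** *The tensor product of two stable lattices is stable.*

By Lemma 1(i), it follows that the tensor product of two sparse lattices is sparse.

Finally, we recall two formulas from [8, Chapters 2 and 3]. For real $s>q-1$, the Wishart law with parameters $(q,s)$ is the probability measure on positive definite $q\times q$ matrices $W$ with density proportional to $(\det W)^{(s-q-1)/2}e^{-\operatorname{tr}W/2}$. For positive semidefinite $S$ it satisfies
$$\mathbf E\,e^{-\operatorname{tr}(SW)/2}=\det(\mathrm{Id}+S)^{-s/2}. \tag{3.4}$$
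The eigenvalues $w_1>\dots>w_q>0$ of $W$ have density
$$\frac1{\Omega(q,s)}\prod_{i=1}^q w_i^{(s-q-1)/2}e^{-w_i/2}\prod_{i<j}(w_i-w_j), \tag{3.5}$$
where
$$\Omega(q,s)=2^{qs/2}\pi^{-q/2}\prod_{i=1}^q\Gamma\Big(\frac i2\Big)\Gamma\Big(\frac{s-i+1}2\Big).$$

## 4. Splitting of the zeta functions

Let $P$ and $Q$ be lattices of ranks $p$ and $q$. Using orthonormal bases of their spans, we view the elements of $P\otimes Q$ as $p\times q$ matrices, and we put
$$\Theta_s(P,Q)=\sum_{X\in P\otimes Q}\det(\mathrm{Id}+{}^tXX)^{-s/2}.$$
This sum is symmetric in $P$ and $Q$, and it equals $1$ when $pq=0$. For $s>q-1$, formula (3.4) gives
$$\Theta_s(P,Q)=\mathbf E\;\theta(P\otimes W^{1/2}Q). \tag{4.1}$$

**Lemma 3.** *For every $K\ge1$ there is a function $\rho_K(s)=Ce^{-cs}$, with $C,c>0$ depending only on $K$, such that*
$$\Theta_s(P,Q)\le(1+\rho_K(s))\max\Big(1,\frac1{K\,d(P)}\Big)^{q}\max\Big(1,\frac1{K\,d(Q)}\Big)^{p} \tag{4.2}$$
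*for all lattices $P,Q$ of ranks $p,q$ and all $s\ge p+q$.*

**Proof.** We may assume that $1\le q\le p$, so that $s\ge2$. By (4.1) and Lemma 2(ii), every expansion $g$ of $P_{\mathbf R}$ satisfies
$$\Theta_s(P,Q)\le|\det g|^q\,\Theta_s(gP,Q).$$
By symmetry, the analogous inequality holds for $Q$. Lemma 1(ii) thus reduces the proof to the case where $d(P)$ and $d(Q)$ are at least $1/K$. Then $KP$ and $KQ$ are sparse, and so is $E=KP\otimes KQ$, by Theorem CY.

Put $u=s/1000$ and $\varphi(w)=\max(1,u/w)^{p/2}$. In $\theta(P\otimes W^{1/2}Q)$, first raise to $u$ the eigenvalues of $W$ that are less than $u$, and then lower the others to $u$. The two inequalities of Lemma 2(ii) give
$$\theta(P\otimes W^{1/2}Q)\le\theta(\sqrt v\,E)\prod_{i=1}^q\varphi(w_i),\qquad v=u/K^4. \tag{4.3}$$

We first bound $\theta(\sqrt v\,E)$. Put $v_0=2\pi t_{pq}^2$. Theorem RS says that $\theta(\sqrt{v_0}\,E)\le3/2$. Since $pq\le s^2$, we have $v\ge2v_0$ as soon as $s$ exceeds a bound depending only on $K$. The non-zero vectors of $E$ have length at least $1$, so in that case
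$$\theta(\sqrt v\,E)\le1+\tfrac12e^{-(v-v_0)/2}\le1+e^{-v/4}.$$
For the remaining values of $s$, Lemma 2(ii) gives $\theta(\sqrt v\,E)\le\frac32\max(1,v_0/v)^{pq/2}$, which is bounded in terms of $K$.

It now suffices to prove that
$$F(q,s):=\mathbf E\prod_{i=1}^q\varphi(w_i)\le1+2^{1-s/2}. \tag{4.4}$$
We separate the least eigenvalue, as is done in [2, 3]. In what follows, $\varphi$ is kept fixed while the parameters of the Wishart law vary, and $F(0,\cdot)=1$. Put $\nu=s-q+1$, so that
$$\nu\ge p+1,\qquad s+1\le2\nu,\qquad u\le s/1000. \tag{4.5}$$
The region $w_q\ge u$ contributes at most $1$ to $F(q,s)$. In the region $w_q<u$, we insert the bounds $w_i-w_q\le w_i$ and $e^{-w_q/2}\le1$ in (3.5), and drop the condition $w_{q-1}>w_q$. The variables $w_1,\dots,w_{q-1}$ then carry the weight corresponding to the parameters $(q-1,s+1)$. Hence
$$F(q,s)\le1+\kappa\,F(q-1,s+1),\qquad \kappa=\frac{\Omega(q-1,s+1)}{\Omega(q,s)}\int_0^u\varphi(w)\,w^{\nu/2-1}\,dw .$$
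The integral equals $2u^{\nu/2}/(\nu-p)$. The duplication formula and the inequality $\Gamma(x+y)\le(x+y)^y\,\Gamma(x)$ give
$$\frac{\Omega(q-1,s+1)}{\Omega(q,s)}=\frac{2^{\nu/2-1}\,\Gamma\big(\frac{s+1}2\big)}{\Gamma\big(\frac q2\big)\,\Gamma(\nu)}\le\frac{(s+1)^{\nu/2}}{2\,\Gamma(\nu)} .$$
Since $\Gamma(\nu)\ge(\nu/2e)^\nu$, we deduce from (4.5) that
$$\kappa\le\frac{(u(s+1))^{\nu/2}}{\Gamma(\nu)}\le\Big(\frac{4e}{\sqrt{1000}}\Big)^\nu\le2^{-\nu}.$$
Replacing $(q,s)$ by $(q-1,s+1)$ increases $\nu$ by $2$ and preserves (4.5). We may therefore iterate, and we obtain $F(q,s)\le\sum_{r\ge0}2^{-r\nu}\le1+2^{1-\nu}$. This proves (4.4). ∎

We write $\rho=\rho_1$. A sublattice $M$ of an orthogonal sum $A\oplus B$ is called *split* if $M=(M\cap A)\oplus(M\cap B)$.

**Proposition.** *Let $L$ be a stable lattice of rank $n$, and let $A$ be a sublattice of determinant $1$ and of rank $a$, with $0<a<n$. Put $B=L/A$ and $b=n-a$. Then $A$, $B$ and $A\oplus B$ are stable. Let $s>n$ and $0<k<n$. For $0\le i\le a$ and $0\le j\le b$, put*
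$$Y_{i,j}=\zeta_i(A,s-j)\,\zeta_j(B,s-a+i).$$

*(i) We have $\zeta_k(L,s)\le\zeta_k(A\oplus B,s)$, with equality only if $L=A\oplus B$.*

*(ii) We have $\zeta_k(A\oplus B,s)\le(1+\rho(s))\sum_{i+j=k}Y_{i,j}$.*

*(iii) Let $K\ge 1$ satisfy $\rho_K(s)\le1/K$, and let $i+j=k$. The sum of $(\det M)^{-s}$ over the primitive non-split sublattices $M$ of $A\oplus B$ of rank $k$ with $\operatorname{rank}(M\cap A)=i$ is at most $2Y_{i,j}/K$.*

**Proof.** The sublattice $A$ is primitive because $L$ is sparse, and the stability assertions follow from Section 3.

We sort the sublattices $M$ of $L$ according to the pair $M_1=M\cap A$, $M_2=\mathrm{pr}\,M$. Fix sublattices $M_1\subset A$ and $M_2\subset B$, of ranks $i$ and $j$. Let $\overline M_1$ be the primitive sublattice of $A$ with the same span as $M_1$, and let $\ell=[\overline M_1:M_1]$. Put
$$P=A/\overline M_1,\qquad Q=M_2^*,\qquad p=a-i,\qquad q=j.$$
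Choose a basis $y_1,\dots,y_j$ of $M_2$, and vectors $z_r\in A_{\mathbf R}$ with $y_r+z_r\in L$. The sublattices attached to $(M_1,M_2)$ are
$$M=M_1+\sum_{r=1}^j\mathbf Z\,(y_r+z_r+x_r),\qquad x_r\in A,$$
and they correspond bijectively to the classes of $x_1,\dots,x_j$ modulo $M_1$.

Let $X$ be the linear map from $(M_2)_{\mathbf R}$ to $P_{\mathbf R}$ that sends $y_r$ to the orthogonal projection of $z_r+x_r$. It runs over a coset $X_0+P\otimes Q$ and takes each value $\ell^j$ times. The projection of $M$ orthogonally to $M_1$ is the graph of $X$ over $M_2$. Therefore
$$\det M=\det M_1\,\det M_2\,\det(\mathrm{Id}+{}^tXX)^{1/2}.$$
By (3.4) and Lemma 2(i), the pair $(M_1,M_2)$ contributes to $\zeta_k(L,s)$ at most
$$\ell^j\,(\det M_1\det M_2)^{-s}\,\Theta_s(P,Q), \tag{4.6}$$
with equality if and only if $X_0\in P\otimes Q$. For the lattice $A\oplus B$ we take all $z_r=0$, and (4.6) is the exact contribution. This proves the inequality in (i).

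Suppose that $L\neq A\oplus B$. Then $L$ contains a vector $y+z$ with $y\in B\setminus\{0\}$ and $z\in A_{\mathbf R}\setminus A$. Choose $w\in A^*$ with $w\cdot z\notin\mathbf Z$. Write $k=i+j$ with $0\le i<a$ and $1\le j\le b$. Choose $M_1$ of rank $i$ orthogonal to $w$, and $M_2$ of rank $j$ containing $y$. Then $w\in P^*$ and $w\cdot X_0y\equiv w\cdot z$ modulo $1$. Hence $X_0\notin P\otimes Q$, and the inequality in (i) is strict.

By (3.1) we have $d(P)\ge1/\det\overline M_1$ and $d(Q)=1/\det M_2$. Thus
$$\ell^j\,d(P)^{-q}\,d(Q)^{-p}\le(\det M_1)^{j}(\det M_2)^{a-i}. \tag{4.7}$$
Since $s>n\ge p+q$, assertion (ii) follows from (4.6), (4.7) and Lemma 3 with $K=1$.

In (iii), the lattice $M_1$ is primitive and $X\ne0$, so that $p,q\ge1$. We may then replace $\Theta_s(P,Q)$ by $\Theta_s(P,Q)-1$ in (4.6). We claim that
$$\Theta_s(P,Q)-1\le\frac2K\,d(P)^{-q}\,d(Q)^{-p}.$$
If both maxima in (4.2) equal $1$, the left side is at most $\rho_K(s)\le1/K$. Otherwise the right side of (4.2) is at most $2K^{-1}d(P)^{-q}d(Q)^{-p}$. This proves the claim, and (iii) follows from (4.7). ∎

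## 5. Proof of Theorem 2

We call a non-zero stable lattice *simple* if its primitive sublattices other than $\{0\}$ and itself have determinant greater than $1$. Given $n$, $k$ and $s$, we call *extremal* a stable lattice of rank $n$ at which $Z_k(\cdot,s)$ attains its maximum over the stable lattices. Extremal lattices exist by compactness. By Lemma 1(i), they also maximize $Z_k(\cdot,s)$ over the sparse lattices.

**Lemma 4.** *Let $L=A\oplus B$ be extremal, where $A$ is simple of rank $a\ge2$ and $B$ may be zero. For a sublattice $M$ of $L$, let $S$ be the compression to $A_{\mathbf R}$ of the orthogonal projector onto $M_{\mathbf R}$. Define the non-negative numbers*
$$\gamma(M)=\operatorname{tr}S^2-\frac{(\operatorname{tr}S)^2}a,\qquad\delta(M)=\operatorname{tr}S-\operatorname{tr}S^2 .$$
*Then, the sum being over the primitive sublattices of rank $k$,*
$$\sum_M\Big((s-a)\,\gamma(M)-\big(a+1-\tfrac2a\big)\,\delta(M)\Big)(\det M)^{-s}\le0. \tag{5.1}$$

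**Proof.** Let $T$ be a symmetric endomorphism of $A_{\mathbf R}$ of trace zero, extended by zero on $B_{\mathbf R}$. Since $A$ is simple, $e^{tT}A$ is stable for small $|t|$, and so is $e^{tT}L$. The second derivative of $Z_k(e^{tT}L,s)$ at $t=0$ is therefore non-positive.

Put $f(t)=\log\det(e^{tT}M)$. Differentiating the Gram determinant gives
$$f'(0)=\operatorname{tr}(ST),\qquad f''(0)=2\operatorname{tr}(ST^2)-2\operatorname{tr}(STST).$$
The same formulas at other values of $t$ show that $f'$ and $f''$ are bounded independently of $M$. We may thus differentiate the series term by term.

Let $T$ run over an orthonormal basis of the symmetric endomorphisms of $A_{\mathbf R}$ of trace zero. For every symmetric endomorphism $R$ of $A_{\mathbf R}$ we have
$$\sum_TTRT=\tfrac12\big(R+(\operatorname{tr}R)\,\mathrm{Id}\big)-\tfrac1aR.$$
It follows that
$$\sum_Tf'(0)^2=\gamma(M),\qquad\sum_Tf''(0)=a\,\gamma(M)+\big(a+1-\tfrac2a\big)\,\delta(M).$$
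Since $(e^{-sf})''=s\,(sf'^2-f'')\,e^{-sf}$, we obtain (5.1). ∎

If $B=0$, then $\delta(M)=0$ and $\gamma(M)=k(n-k)/n$ for all $M$. Consequently, *an extremal lattice is not simple when $0<k<n$.*

For a subset $I$ of $\{1,\dots,n\}$ and for $0\le t\le n$, put
$$\sigma_t=\sigma_t(I,s)=s-\#\{1\le r\le t:\ r\notin I\}-\#\{t<r\le n:\ r\in I\}.$$

**Lemma 5.** *Every sparse lattice $L$ of rank $n\ge1$ satisfies, for $s>n$ and $0\le k\le n$,*
$$\zeta_k(L,s)\le\sum_{\#I=k}\ \prod_{t\in I}\zeta(\sigma_t)\prod_{t=1}^{n-1}\big(1+\rho(\sigma_t)\big). \tag{5.2}$$

**Proof.** The case $k=0$ is trivial. For $k=n$ we have $\sigma_t=s-n+t$, and (5.2) follows from (2.1). This settles the case $n=1$, and we continue by induction on $n$, with $0<k<n$.

We may assume that $L$ is extremal. It is then not simple, so the Proposition applies to some sublattice $A$ and gives
$$\zeta_k(L,s)\le(1+\rho(s))\sum_{i+j=k}\zeta_i(A,s-j)\,\zeta_j(B,s-a+i).$$
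Since $s-j>a$ and $s-a+i>b$, the induction hypothesis applies to both factors. Let $I'\subset\{1,\dots,a\}$ and $I''\subset\{1,\dots,b\}$ have $i$ and $j$ elements, and put $I=I'\cup(a+I'')$. Then
$$\sigma_t(I',s-j)=\sigma_t(I,s),\qquad\sigma_t(I'',s-a+i)=\sigma_{a+t}(I,s).$$
The product of the terms indexed by $I'$ and $I''$ is thus the term of (5.2) indexed by $I$, without its factor $1+\rho(\sigma_a)$. That factor is at least $1+\rho(s)$, because $\sigma_a\le s$. ∎

**Proof of Theorem 2.** Let $s=n+\tau$. The number $\sigma_t-\tau$ is the cardinality of the symmetric difference of $I$ and $\{t+1,\dots,n\}$. These two sets have $k$ and $n-t$ elements, so
$$\sigma_t\ge\tau+|t-(n-k)|.$$
For $t\in I$ we have moreover
$$\sigma_t=\sigma_{t-1}+1\ge\tau+1+|t-(n-k+1)|.$$
If $t=n-k+1$ belongs to $I$, then $\sigma_t\ge\tau+2$, unless $I$ is the set $I_0=\{n-k+1,\dots,n\}$. Each term of (5.2) with $I\ne I_0$ is therefore at most
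$$G(\tau)=\zeta(\tau+2)\prod_{r\ge1}\zeta(\tau+1+r)^2\prod_{r\ge0}\big(1+\rho(\tau+r)\big)^2,$$
and the term indexed by $I_0$ is at most $\zeta(\tau+1)\,G(\tau)$.

For $x\ge2$ we have $\zeta(x)\le1+3\cdot2^{-x}$. Hence $G(\tau)\le1+Ce^{-c\tau}$ for all $\tau>0$, with absolute constants $C,c>0$. Finally, $\zeta(\tau+1)\le1+2^{-\tau}(1+1/\tau)$. We conclude that
$$\zeta_k(L,n+\tau)\le(1+Ce^{-c\tau})\left(\binom nk+2^{-\tau}\Big(1+\frac1\tau\Big)\right),$$
which implies (2.2). ∎

## 6. Proof of Theorem 3

By Theorem 2, there is a constant $C_\varepsilon\ge1$ such that $\zeta_i(A,\sigma)\le C_\varepsilon\binom ai$ whenever $A$ is sparse of rank $a$ and $\sigma\ge a+\varepsilon$. Put $\eta=1/100$ and $K=2C_\varepsilon^2/\eta$. Choose $s_0$ such that $\rho_K(s)\le1/K$ for $s\ge s_0$.

We fix $s\ge s_0$ and argue by induction on $n\le s-\varepsilon$. There is nothing to prove for $n=1$. Note that the inequality (2.3) also holds, trivially, for $k=0$ and $k=n$.

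We begin with three reductions. First, a sparse lattice $L$ with $\det L>1$ cannot attain the maximum. Indeed, let $g$ be given by Lemma 1(i). Then $\Lambda^kg$ is a contraction and is not an isometry, so the vectors whose norm it preserves form a proper subspace of $\Lambda^kL_{\mathbf R}$. The Plücker vectors of the primitive sublattices of rank $k$ span $\Lambda^kL_{\mathbf R}$. Hence $Z_k(gL,s)>Z_k(L,s)$. It thus suffices to show that every extremal lattice $L$ is isometric to $\mathbf Z^n$.

Secondly, by (3.2) we may assume that $k\le n/2$.

Thirdly, by part (i) of the Proposition, every sublattice of determinant $1$ of an extremal lattice is an orthogonal summand. So $L$ is an orthogonal sum of simple lattices. If they all have rank one, then $L$ is isometric to $\mathbf Z^n$.

Suppose on the contrary that $L=A\oplus B$, with $A$ simple of rank $a\ge2$. The rank $b$ of $B$ is positive, since $L$ is not simple. We shall contradict (5.1). Below, $(i,j)$ runs over the pairs with $i+j=k$, $0\le i\le a$ and $0\le j\le b$. Put
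$$h_i=\binom ai\binom bj\Big/\binom nk,\qquad\mu=\frac{ka}n .$$
The numbers $h_i$ form a hypergeometric distribution, and so
$$\sum i\,h_i=\mu,\qquad\sum j\,h_i=\frac{kb}n,\qquad\sum i^2h_i\le\mu+\mu^2,$$
$$\sum\frac{i(a-i)}a\,h_i=\frac{(a-1)\,k(n-k)}{n(n-1)}\ge\frac\mu4. \tag{6.1}$$
Give each primitive sublattice $M$ of rank $k$ the weight $\omega(M)=(\det M)^{-s}/\binom nk$.

Consider first the non-split sublattices. By part (iii) of the Proposition and the choice of $K$, those with $\operatorname{rank}(M\cap A)=i$ have total weight at most $\eta h_i$. For such an $M$, the operator $S$ has its eigenvalues in $[0,1]$, has rank at most $k$, and has the eigenvalue $1$ with multiplicity at least $i$. Hence $\delta(M)\le j/4$. Since $\delta$ vanishes on split sublattices, we get
$$(a+1)\sum_M\delta(M)\,\omega(M)\le\frac{a+1}4\,\eta\,\frac{kb}n\le\eta\,b\,\mu. \tag{6.2}$$

Now apply the same part of the Proposition with $A$ and $B$ interchanged. The non-split sublattices with $\operatorname{rank}(M\cap B)=j$ have total weight at most $\eta h_i$. There are none for $i=0$, since then $M\subset B$. Therefore
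$$\sum_{M\text{ non-split}}\omega(M)\le\eta\sum_{i\ge1}h_i\le\eta\min(1,\mu). \tag{6.3}$$

We turn to the split sublattices. Put
$$u_i=Z_i(A,s)\,Z_j(B,s)\Big/\binom nk,\qquad v_i=Z_i(\mathbf Z^a,s)\,Z_j(\mathbf Z^b,s)\Big/\binom nk .$$
The split sublattices with $\operatorname{rank}(M\cap A)=i$ have total weight $u_i$, and they satisfy $\gamma(M)=i(a-i)/a$. We have $v_i\ge u_i$ by the induction hypothesis, and $v_i\ge h_i$ by counting coordinate sublattices. Since $L$ is extremal,
$$Z_k(L,s)\ge Z_k(\mathbf Z^n,s)\ge\binom nk\sum v_i .$$
Together with (6.3), this gives $\sum(v_i-u_i)\le\eta\min(1,\mu)$.

The numbers $r_i=\max(0,h_i-u_i)$ satisfy $r_i\le v_i-u_i$ and $r_i\le h_i$. By the Cauchy–Schwarz inequality,
$$\Big(\sum i\,r_i\Big)^2\le\sum r_i\ \sum i^2h_i\le\eta\min(1,\mu)\,(\mu+\mu^2)\le2\eta\mu^2 .$$
Using $u_i\ge h_i-r_i$ and (6.1), we obtain
$$\sum_M\gamma(M)\,\omega(M)\ge\sum\frac{i(a-i)}a\,u_i\ge\Big(\frac14-\sqrt{2\eta}\Big)\mu\ge\frac\mu{10}. \tag{6.4}$$
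Since $s-a>b$ and $\eta=1/100$, the estimates (6.2) and (6.4) show that the sum in (5.1) is positive. This contradiction proves the theorem. ∎

## 7. Proof of Theorem 1

The cases $k=0$ and $k=n$ are trivial. By Lemma 1(i) and (3.2), we may assume that $L$ is stable and that $1\le k\le n/2$. The constants implied by $\ll$ are absolute.

We have $N_k(L,H)\le H^{n+\tau}Z_k(L,n+\tau)$. Taking $\tau=1/\log(eH)$ in Theorem 2, we find
$$N_k(L,H)\ll\left(\binom nk+\log H\right)H^n. \tag{7.1}$$
It remains to remove the logarithm when $H$ is very large. For this we use Schmidt's method [11, 12] of raising the rank by one, keeping track of the dimension.

Put $m=n-k+1$ and $H'=\sqrt k\,H^{1-1/k}$, and assume that $H\ge(nt_n)^k$. Let $M$ be primitive of rank $k$, with $\det M\le H$. By Minkowski's theorem, $M^*$ contains a primitive vector of length at most $\sqrt k\,(\det M)^{-1/k}$. Its orthogonal in $M$ is a primitive sublattice $M'$ of rank $k-1$ and of determinant $D\le H'$. The lattice $M$ is determined by $M'$ and by a pair $\pm x$ of non-zero vectors of $E=L/M'$ of length at most $r=H/D$.

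The lattice $E$ has rank $m$ and determinant $1/D$. Its dual is contained in $L^*$, and so is sparse. Moreover, $u=r/\sqrt m$ is at least $t_n$. By Poisson's formula and Theorem RS, the number of vectors of $E$ of length at most $r$ does not exceed
$$e^{\pi m}\sum_{x\in E}e^{-\pi|x|^2/u^2}=e^{\pi m}D\,u^m\sum_{y\in E^*}e^{-\pi u^2|y|^2}\le\frac32\,D\,(24u)^m .$$
Consequently,
$$N_k(L,H)\le\Big(\frac{24H}{\sqrt m}\Big)^m\sum_{\det M'\le H'}(\det M')^{k-n}, \tag{7.2}$$
where $M'$ runs over primitive sublattices of rank $k-1$.

For $k=1$, this gives $N_1(L,H)\le(24/\sqrt n)^nH^n\ll H^n$ when $H\ge nt_n$. For smaller $H$ we have $\log H\ll n$, and (7.1) applies. This proves (1.1) for $k=1$.

In general, let $c_4$ be a large absolute constant, and put
$$H_k=n^{c_4k^3n},\qquad\beta_k=\prod_{j=1}^k\left(2n\,j^{j/2}\Big(\frac{24}{\sqrt{n-j+1}}\Big)^{n-j+1}\right).$$
In particular, $H_k\ge(nt_n)^k$. We show by induction on $k$ that
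$$N_k(L,H)\le\beta_kH^n\qquad\text{for }H\ge H_k. \tag{7.3}$$
We have just seen this for $k=1$. Let $k\ge2$ and $H\ge H_k$.

By Theorem 2, the terms of the sum in (7.2) with $\det M'\le H_{k-1}$ contribute at most
$$H_{k-1}^{k+1}\,Z_{k-1}(L,n+1)\ll2^nH_{k-1}^{k+1}.$$
We have $\beta_{k-1}\ge n^{-nk/2}$. Also $H^{k-1}\ge n^{c_4kn}H_{k-1}^{k+1}$, because $(k-1)k^3-(k+1)(k-1)^3\ge k$. If $c_4$ is large enough, this contribution is therefore at most $\beta_{k-1}H^{k-1}$.

By the induction hypothesis, for every $t>0$ there are at most $\beta_{k-1}t^n$ sublattices $M'$ with $H_{k-1}<\det M'\le t$. By partial summation, the remaining terms contribute at most
$$\frac nk\,\beta_{k-1}\,H'^{\,k}=\frac nk\,k^{k/2}\,\beta_{k-1}\,H^{k-1}.$$
Inserting both bounds in (7.2) proves (7.3).

For $j\le k\le n/2$ we have $j\le n/2\le n-j+1$, and $\sum_{j\le k}(n-2j+1)=k(n-k)\ge kn/2$. Hence
$$\beta_k\le\Big(2n\cdot24^n\,(n/2)^{-n/4}\Big)^k.$$
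The right side is at most $1$ for all large $n$, so that $\beta_k\ll1$. Thus (1.1) holds for $H\ge H_k$.

Finally, let $2\le k\le n/2$ and $H\le H_k$. We have $\binom nk\ge\binom n2$, and $\binom nk\ge\binom n5$ if $k\ge5$. It follows that
$$\log H\le c_4k^3n\log n\ll\binom nk,$$
and (1.1) follows from (7.1). ∎

## References

[1] H. Chen and Y. Yuan, *On the tensor product of semistable Hermitian adelic vector bundles over an adelic curve*, preprint (2026), arXiv:2611.28474.

[2] Z. Chen and J. J. Dongarra, *Condition numbers of Gaussian random matrices*, SIAM J. Matrix Anal. Appl. 27 (2005), 603–620.

[3] A. Edelman, *Eigenvalues and condition numbers of random matrices*, SIAM J. Matrix Anal. Appl. 9 (1988), 543–560.

[4] Y. Eisenberg, O. Regev and N. Stephens-Davidowitz, *A tight reverse Minkowski inequality for the Epstein zeta function*, arXiv:2201.05201.

[5] M. B. Hastings, *Quantum codes from high-dimensional manifolds*, arXiv:1608.05089.

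[6] S. Kim, *Counting rational points of a Grassmannian*, arXiv:1908.01245.

[7] M. Koecher, *Über Dirichlet-Reihen mit Funktionalgleichung*, J. Reine Angew. Math. 192 (1953), 1–23.

[8] R. J. Muirhead, Aspects of Multivariate Statistical Theory. Wiley, New York, 1982.

[9] O. Regev and N. Stephens-Davidowitz, *A reverse Minkowski theorem*, Ann. of Math. 199 (2024), 1–49.

[10] P. Sarnak and A. Strömbergsson, *Minima of Epstein's zeta function and heights of flat tori*, Invent. Math. 165 (2006), 115–151.

[11] W. M. Schmidt, *On heights of algebraic subspaces and diophantine approximations*, Ann. of Math. 85 (1967), 430–472.

[12] W. M. Schmidt, *Asymptotic formulae for point lattices of bounded determinant and subspaces of bounded height*, Duke Math. J. 35 (1968), 327–339.

[13] U. Shapira and B. Weiss, *Stable lattices and the diagonal group*, J. Eur. Math. Soc. 18 (2016), 1753–1767.

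[14] J. L. Thunder, *Asymptotic estimates for rational points of bounded height on flag varieties*, Compositio Math. 88 (1993), 155–186.
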